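\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{notn}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\nc}{\mathrm{nc}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
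\DeclareMathOperator{\Spec}{Spec}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1:}}

\title{Maximal $p$-adic Monodromy at Large Ordinary Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a smooth projective family over a finitely generated subring of $\C$. At a prime of generically ordinary reduction, the graded pieces of the slope filtration define a $p$-adic monodromy group. We prove that, outside a proper closed set of primes, this group is as large as the complex monodromy group $G$ allows: it contains the image of the $\Z_p$-points of a Levi subgroup of the simply connected cover of $G$. This extends Igusa's theorem from modular curves to arbitrary families. For instance, the $p$-adic monodromy of any $g$-dimensional abelian scheme with Zariski dense symplectic monodromy is $\GL_g(\Z_p)$ at almost every prime. We also find the asymptotic number of non-ordinary fibres in any one-parameter family.
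\end{abstract}

\tableofcontents

\section{Introduction}

Fix a finitely generated ring $R\subset\C$, a smooth $R$-scheme $S$, a smooth projective morphism $f:X\to S$, and a degree $w$. We assume that $f$ and $S\to\Spec R$ have geometrically connected fibres. Two kinds of monodromy group are attached to these data, and our aim is to compute one from the other. The first is the Zariski closure $G\subset\GL(V)$ of the image of $\pi_1(S(\C),s)$, where $V=H^w(X_s(\C),\C)$. We assume throughout that $G$ is connected, which can be arranged by a finite \'etale cover. It is then semisimple \cite{Del71}.

The second depends on a maximal ideal $\pp\subset R$. Let $k=\overline{\F}_p$ be an algebraic closure of $R/\pp$ and let $W=W(k)$. A point $x\in S(k)$ is \emph{ordinary} if the Newton and Hodge polygons of $H^w_{\mathrm{cris}}(X_x/W)$ agree, and $\pp$ is \emph{ordinary} if such a point exists. Over the ordinary locus the cohomology has a slope filtration, whose graded pieces are Tate twists of unit-root crystals \cite{Kat79}. These correspond \cite[4.1.1]{Kat73} to a representation
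\[ \rho_\pp:\pi_1(S_k^{\mathrm{ord}})\longrightarrow\prod_i\GL(L_i), \]
where $L_i$ is a free $\Z_p$-module of rank $h^{i,w-i}$. Its image $\Gamma_\pp$ is the \emph{$p$-adic monodromy group}. We say that a statement holds for \emph{almost all} $\pp$ if it holds outside a proper closed subset of $\Spec R$. For a ring of integers this means all but finitely many $\pp$.

The corresponding $\ell$-adic groups are known to be maximal for large $\ell$ in every family. This is strong approximation in characteristic zero \cite{MVW84,Nor87}, and a theorem of Cadoret, Hui and Tamagawa \cite{CHT17} in characteristic $p\neq\ell$. At $\ell=p$, Igusa \cite{Igu68} proved that $\Gamma_\pp=\Z_p^\times$ for the modular curve. His theorem has been extended to Hilbert and Siegel modular varieties \cite{Rib75,FC90}, to moduli of curves \cite{Eke91,AP08}, and to Shimura varieties of Hodge type \cite{Hid09,vHX21,KS21}; see \cite{Cha08} for a survey of methods. These proofs use Hecke correspondences, special points or explicit degenerations, none of which an arbitrary family need have. For general families, D'Addezio's parabolicity theorem \cite{DAd23} determines the Zariski closure of $\Gamma_\pp$, and Bhatnagar \cite{Bha26} compares $\Gamma_\pp$ with inertia groups up to finite index. Neither result controls the index of $\Gamma_\pp$ in the integral points of its closure. Modulo $p$, the question of how such groups vary with $p$ is closely related to the conjectures of Caruso, F\"urnsinn and Vargas-Montoya \cite{CFV25} on reductions of $D$-finite series.

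The difficulty is that $\rho_\pp$ does not come from a fixed object in characteristic zero. It ramifies along the non-ordinary locus, whose degree grows with $p$. What does come from characteristic zero is the Gauss--Manin connection, for which the conjugate filtration is horizontal. We will see that, for almost all $\pp$, this prevents the conjugate filtration from satisfying any algebraic relation of bounded height. The main work is to extract such a relation from each way in which $\Gamma_\pp$ could be too small.

\subsection{Maximality Theorems}

\subsubsection{The Symplectic Case}

We begin with the case in which the statement is most concrete.

\begin{thm}\label{spthm}
Suppose that $w$ is odd and $G=\Sp(V)$. Then almost every $\pp$ is ordinary, and for almost every $\pp$ the projection
\[ \Gamma_\pp\longrightarrow\prod_{i<w/2}\GL(L_i) \]
is an isomorphism. In particular, if $X\to S$ is an abelian scheme of dimension $g$ with monodromy Zariski dense in $\Sp_{2g}$, then for almost all $\pp$ the action of $\pi_1(S_k^{\mathrm{ord}})$ on the $p$-power torsion points has image $\GL_g(\Z_p)$.
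\end{thm}

Thus the Igusa tower stays irreducible over any Hodge generic curve in $\mathcal{A}_g$, at almost all primes. The theorem applies to the families $y^2=P(x)(x-t)$ with $P$ squarefree of degree $2g$ \cite[\S10.1]{KS99}, and to generic pencils of odd-dimensional hypersurfaces. The assertion that $\pp$ is ordinary is an easy by-product of the proof; see \cite{Zhu26} for explicit results of this kind on hyperelliptic families.

\subsubsection{The General Case}

Put $L=\bigoplus L_i$, and let $\mu$ be the cocharacter of $\GL(L)$ of weight $i$ on $L_i$. If $\cG\subset\GL(L)$ is a semisimple $\Z_p$-group scheme normalized by $\mu$, we write $\cM\subset\cG$ for the centralizer of $\mu$. It is a Levi subgroup, and we write $\widetilde\cM$ for its preimage in the simply connected cover of $\cG$.

\begin{thm}\label{mainthm}
For almost every ordinary $\pp$ there is a semisimple $\Z_p$-group scheme $\cG\subset\GL(L)$ with the same root datum as $G$, on which $\mu$ acts through a conjugate of the Hodge cocharacter, such that
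\[ \mathrm{im}\big(\widetilde\cM(\Z_p)\to\cM(\Z_p)\big)\ \subset\ \Gamma_\pp\ \subset\ \cM(\Z_p). \]
In particular, $\Gamma_\pp$ contains the kernel of $\cM(\Z_p)\to\cM(\F_p)$, its index in $\cM(\Z_p)$ is at most $|\pi_1(G)|$, and $\Gamma_\pp=\cM(\Z_p)$ if $G$ is simply connected.
\end{thm}

Nothing is assumed about the Hodge numbers or the degenerations of $f$, and $G$ need not be simple.

\begin{rem}
The lower bound is sharp. For $H^2$ of the square of the Legendre family, $G=\mathrm{PGL}_2$ and $\Gamma_\pp$ is the group of squares in $\cM(\Z_p)=\Z_p^\times$. We do not treat non-ordinary $\pp$, and we do not make the exceptional set of primes explicit.
\end{rem}

\subsection{Non-Ordinary Fibres}

One step of the proof has independent interest. For a one-parameter family of abelian varieties, the degree of the Hasse invariant bounds the number of non-ordinary fibres from above \cite{LSZ08}. Cavalieri and Pries \cite{CP23} count these fibres with multiplicity in families of curves, and deduce the growth rate of their number in special families where the multiplicities are known. We obtain the growth rate in general.

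\begin{thm}\label{countthm}
Suppose that $S$ is a curve. There is a rational number $c\geq0$ such that, for every $\varepsilon>0$ and almost every ordinary $\pp$, the number of non-ordinary points of $S(k)$ differs from $cp$ by at most $\varepsilon p$. For an abelian scheme with $G=\Sp_{2g}$, the number $c$ is the stable degree of the Hodge bundle, and all but at most $\varepsilon p$ of the zeros of the Hasse invariant are simple.
\end{thm}

\section{Frobenius in Adapted Frames}\label{framesec}

Until \S\ref{appsec} the base is a curve. We may enlarge $R$ by adjoining finitely many complex numbers, so any data of finite type over $\C$ can be spread out over $R$. We take $R$ smooth over $\Z$, and lift each map $R\to k$ to $W$. Since we discard finitely many residue characteristics, $p$ is always large compared with the fixed data.

\subsection{The Torsor of Frames}

Call the given curve $S_0$. By semistable reduction \cite{KKMS73} there is a dense open subscheme $S$ of a finite cover of $S_0$ over which the family extends to a semistable family on the smooth compactification $\overline S$. This does not change $G$. We refer to the points of $\overline S\setminus S$ as boundary points. Let $H$ be the logarithmic de Rham cohomology in degree $w$. Over $\C$ it is the canonical extension of the Gauss--Manin connection, and has nilpotent residues \cite{Ste76}.

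Choose a finite sum $\cT(V)$ of spaces $V^{\otimes i}\otimes V^{\vee\otimes j}$ so that $G$ is the pointwise stabilizer of its space of invariants $I\subset\cT(V)$. Then $I$ is also the space of global horizontal sections of $\cT(H)$, and these sections come from $S_0$. The isomorphisms $V\otimes\cO\to H$ respecting all the tensors in $I$ form a $G$-torsor $\cP$ on $\overline S$. By the theorem of the fixed part, the adjoint bundle $\mathrm{ad}\,\cP\subset\mathrm{End}(H)$ is a sub-variation of Hodge structure. Its Hodge filtration has the type of a cocharacter $\nu$ of $G^{\mathrm{ad}}$, the Hodge cocharacter.

\begin{notn}
We write $\g=\bigoplus\g_i$ for the grading of $\mathrm{Lie}\,G$ by $\nu$. The subgroups $M$, $U^+$, $U^-$ have Lie algebras $\m=\g_0$, $\g_{>0}$, $\g_{<0}$. We put $P^\pm=MU^\pm$ and $\Omega=U^+MU^-$. The Levi component of $q\in P^+$ is $q_M$.
\end{notn}

The Hodge filtration reduces $\cP$ to a $P^+$-torsor $\cP^+$ over $S$, and this reduction extends to $\overline S$ because $G/P^+$ is proper. A \emph{frame} is a local section of $\cP^+$. Frames exist Zariski locally, as $P^+$ is connected and the base is a complex curve. After shrinking $S$ to an affine curve, we fix a frame $\mathbf e$ on $S$, an \'etale map $t:S\to\mathbb A^1$, and a frame $\mathbf e_z$ near each boundary point $z$. Let $\partial=d/dt$. In the frame $\mathbf e$, Griffiths transversality gives
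\[ \nabla=\partial+A,\qquad A\in\g_{\geq-1}\otimes\cO(S). \]
Let $\theta$ and $A_0$ be the components of $A$ in degrees $-1$ and $0$.

We spread all of this out over $R$, with $G$ split and $I$ a direct summand. We arrange that the Hodge cohomology sheaves are locally free, and that the Hodge filtrations and the global horizontal sections commute with base change.

\subsection{The Normal Form}

Let $U\subset\overline S$ be an affine open, and let $F$ be a logarithmic Frobenius lift on the $p$-adic completion $\widehat\cO_U$ of $\cO(U_W)$. Then $H\otimes\widehat\cO_U$ carries a horizontal $F$-linear Frobenius $\varphi$, whose linearization is invertible after inverting $p$ \cite[2.24]{HK94}. We use the following form of Mazur's theorem \cite{Maz73}, \cite[\S8]{BO78}. For a smooth projective scheme over the Witt vectors of a perfect field, with torsion-free Hodge cohomology and with $p$ large, the matrix of $\varphi$ in a basis adapted to the Hodge filtration is an invertible matrix times the diagonal matrix with entries $p^i$ on $\mathrm{gr}^i$.

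\begin{prop}\label{normalform}
For almost every ordinary $\pp$ there is an identification $V_W=L\otimes W$ with the following properties.
\begin{itemize}
\item[(i)] The group $G_W$ descends to a subgroup $\cG\subset\GL(L)$ on which $\mu$ acts through $\nu$.
\item[(ii)] The module $I_W$ is spanned by $\mu$-homogeneous tensors $s\in\cT(L)$, and the corresponding sections satisfy $\varphi(s)=p^{\deg s}s$.
\item[(iii)] In any frame on $U$ and for any $F$, we have $\varphi=g\,\mu(p)\circ(1\otimes F)$ on $L\otimes\widehat\cO_U$, with $g\in\cG(\widehat\cO_U)$.
\end{itemize}
\end{prop}

\begin{proof}
If $s$ is a global horizontal section of $\cT(H_W)[1/p]$, then $\varphi(s)$ is horizontal and independent of $F$. It is therefore a global section on the formal completion of $\overline S_W$, and is algebraic by Grothendieck's existence theorem. So $\varphi$ preserves $I_W[1/p]$.

Let $x$ be an ordinary point, lifted to $W$. Its cohomology is $H_x=L\otimes W$, with Frobenius acting by $p^i$ on $L_i$ \cite[1.6.1]{Kat79}. Use a point of $\cP$ over $x$ to identify $H_x$ with $V_W$. The submodule $I_W$ is saturated and rationally Frobenius-stable, so it is graded and descends to $\Z_p$. This gives (ii), and its stabilizer is a group $\cG$ normalized by $\mu$. By Mazur's theorem, $\mu$ splits the Hodge filtration of $H_x$ modulo $p$. The cocharacter of $G^{\mathrm{ad}}$ induced by $\mu$ is therefore conjugate to $\nu$ over $k$, and hence over $W$. Changing the point of $\cP$ gives (i).

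Define $g$ by the formula in (iii). It fixes $I$ by (ii), so $g\in\cG(\widehat\cO_U[1/p])$. Let $k'$ be the perfection of $k(S)$. The lift $F$ defines a Frobenius-equivariant map $\widehat\cO_U\to W(k')$ which is injective modulo $p$, so it suffices to check that $g$ is integral over $W(k')$. There Mazur's theorem gives $\varphi(\mathrm{Fil}^i\,\mathrm{End}H)\subset p^i\,\mathrm{End}H$. A vector $\xi\in\g_i(\Z_p)$ lies in $\mathrm{Fil}^i$, and $\varphi(\xi)=p^i\Ad(g)\xi$. Hence $\Ad(g)$ is integral. Since $\Ad:\cG\to\mathrm{SL}(\g)$ is finite, so is $g$.
\end{proof}

From now on $\pp$ is such a prime and $K=k(S)$. We write $F$ also for $1\otimes F$ acting on $L$, $\g$ and $\cG$; it preserves $M$, $U^\pm$ and each $\g_i$. Unless we say otherwise, $g$ refers to the frame $\mathbf e$ and the lift with $F(t)=t^p$, and $\bar g:S_k\to G_k$ is its reduction. The flag $\bar gP^-$ is the group-theoretic form of the conjugate filtration.

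\begin{lem}\label{rules}
The coset $\bar gU^-$ does not depend on the Frobenius lift. Multiplying the frame on the right by $q\in P^+$ replaces $g$ by $q^{-1}g\,\mu(p)F(q)\mu(p)^{-1}$, and so replaces $\bar g$ by $q^{-1}\bar gF(q_M)$. Moreover,
\begin{equation}\label{horiz}
\partial\bar g+A\bar g=t^{p-1}\,\bar g\,F(\theta).
\end{equation}
\end{lem}

\begin{proof}
The second assertion is immediate. Horizontality of $\varphi$ reads
\[ \partial g+Ag=pt^{p-1}g\,\mu(p)F(A)\mu(p)^{-1}, \]
which reduces to \eqref{horiz}. Let $A^{(n)}$ be the matrix of $\nabla^n$. By Taylor's formula, passing to another lift $F'$ multiplies $g$ on the right by
\[ \sum_{n\geq0}\mu(p)F(A^{(n)})\mu(p)^{-1}\,\frac{(F'(t)-F(t))^n}{n!}. \]
The weights of $A^{(n)}$ are at least $-\min(n,w)$. So for $p>w+1$ this sum is congruent modulo $p$ to $1$ plus terms of negative weight. As it lies in $G$, its reduction lies in $U^-$.
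\end{proof}

\subsection{The Slope Filtration}

Let $\Lambda$ be the completed local ring of $S_W$ at the generic point of $S_k$. Let $\Lambda^{\mathrm{ur}}$ be its completed maximal unramified extension, with residue field $K^s$. When $\bar g\in\Omega(K)$ we write
\[ g=\hat\tau\hat m\hat u,\qquad \bar g=\tau mu \]
for the decompositions in $U^+MU^-$ over $\Lambda$ and over $K$. Let $\tau_1\in\g_1\otimes K$ and $b\in\g_{-1}\otimes K$ be the components of $\log\tau$ and $\log u$ in degrees $1$ and $-1$.

\begin{lem}\label{slope}
A point $z\in S(k)$ is ordinary if and only if $\bar g(z)\in\Omega$. There are $m'\in\cM(\Lambda)$ and $y\in\cM(\Lambda^{\mathrm{ur}})$ such that
\[ m'\equiv\hat m\,\big(1+p[b,F\tau_1]\big)\pmod{p^2},\qquad y=m'F(y),\qquad\gamma(y)=y\,\rho_\pp(\gamma) \]
for all $\gamma\in\mathrm{Gal}(K^s/K)$.
\end{lem}

\begin{proof}
Work over the open set where $\bar g\in\Omega$. Changing the frame by $\hat\tau$ replaces $g$ by an element congruent to $\hat m\hat u(1+pF\tau_1)$ modulo $p^2$. Since $\Ad(u)F\tau_1=F\tau_1+[b,F\tau_1]$ up to terms of negative degree, this element has $U^+$-component $\equiv1\pmod p$ and $M$-component $\equiv\hat m(1+p[b,F\tau_1])\pmod{p^2}$.

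If the $U^+$-component is $\equiv1\pmod{p^n}$, changing the frame by it makes it $\equiv 1\pmod{p^{n+1}}$ and leaves the $M$-component unchanged modulo $p^{n+1}$. In the limit we get a frame in which $g=m'u'\in P^-$. There $\varphi$ preserves each $L_{\leq i}$ and acts on the graded piece by $p^im'F$. So the fibres are ordinary and this is the slope filtration. Lang's theorem and the smoothness of $\cM$ provide $y$. It trivializes the graded unit-root crystals, and so computes $\rho_\pp$.

Conversely, let $z$ be ordinary and let $r$ be the rank of $L_{\leq i}$. On $\bigwedge^rL$, the Frobenius divided by its least Hodge power of $p$ has rank one modulo $p$ and is not nilpotent. This says that the minor of $\bar g(z)$ on $L_{\leq i}$ is non-zero. Hence $\bar g(z)$ lies in the open cell of $\GL(L)$ defined by $\mu$, which meets $G$ in $\Omega$ \cite[2.1.8, 2.1.11]{CGP15}.
\end{proof}

In the frame $\mathbf e\tau$ over $K$, equation \eqref{horiz} shows that the connection matrix lies in $\g_{\leq0}$. It also lies in $\g_{\geq-1}$. So the connection is $\partial+B+\theta$, with $B\in\m\otimes K$. Computing $B$ directly, and then taking the parts of \eqref{horiz} of degrees $0$ and $-1$, we obtain
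\begin{equation}\label{Beq}
B=A_0+[\theta,\tau_1]=-\partial m\cdot m^{-1},\qquad \partial b=t^{p-1}F(\theta)-\Ad(m^{-1})\theta.
\end{equation}
We put $\nabla'=\partial+B$.

\section{Differential Constraints of Bounded Height}\label{heightsec}

The \emph{height} $\hgt$ of a tuple of elements of $K$ is the degree of the least effective divisor on $\overline S_k$ bounding their poles. The height of a subspace of $K^n$ is the degree of the associated map to the Grassmannian. Heights are invariant under constant linear changes of coordinates, and $F$ multiplies them by $p$. Differentiation and fixed operations of linear algebra increase them by at most a bounded factor and a bounded constant. Here and below, the word \emph{bounded} and the symbol $O(\cdot)$ refer to constants independent of $\pp$.

\subsection{Passing to Positive Characteristic}

The following lemma carries the density of the complex monodromy over to characteristic $p$. Using constructibility to control differential constraints at almost all primes at once is a technique of Urbanik \cite{Urb22}; we need only a linear version.

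\begin{lem}\label{transfer}
Fix a representation $E$ of $G$ over $R$ and a number $D$. For almost all $\pp$, every subspace of $E\otimes K$ which has height at most $D$ and is stable under $\nabla=\partial+A$ is stable under $G_K$.
\end{lem}

\begin{proof}
Maps of degree at most $D$ from $\overline S$ to the Grassmannians of $E$ are parametrized by an $R$-scheme of finite type. Those which are $\nabla$-stable but not $G$-stable form a constructible subset. Over $\C$, a $\nabla$-stable subspace defines a sub-local system, and so is stable under the Zariski closure $G$ of the monodromy. The constructible subset therefore has empty generic fibre, and we conclude by Chevalley's theorem.
\end{proof}

\subsection{Relations on the Conjugate Flag}

Choose a Borel subgroup in $P^+$, and let $\Delta$ be the set of simple roots which are not roots of $M$. For a dominant character $\lambda$ of $M$, put
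\[ E_\lambda=\{a\in\cO(G): a(xmu)=\lambda(m)^{-1}a(x)\text{ for }x\in G,\ m\in M,\ u\in U^-\}, \]
with $G$ acting by left translation. This is the space of sections of a globally generated line bundle on $Y=G/P^-$. Over $\C$ it is irreducible, and its highest weight vector $h_\lambda$ is given on $\Omega$ by $h_\lambda(\tau mu)=\lambda(m)^{-1}$.

Let $e$ be the order of the centre of the simply connected cover $\widetilde G$. For $\alpha\in\Delta$, let $\varpi_\alpha$ be the fundamental weight, and put $\lambda_\alpha=e\varpi_\alpha$ and $h_\alpha=h_{\lambda_\alpha}$. The divisor of $h_\alpha$ is $eD_\alpha$, where $D_\alpha\subset Y$ is a Schubert divisor. The character $\lambda_0=\sum\lambda_\alpha$ defines an ample line bundle, and $\Omega$ is the locus where $h=\prod h_\alpha$ does not vanish. Since $F$ preserves $M$ and $P^+$, there is a permutation $\alpha\mapsto\alpha'$ of $\Delta$, depending on $\pp$, such that $\varpi_\alpha\circ F=\varpi_{\alpha'}^{\,p}$.

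As $F(\theta)\in\g_{-1}$, equation \eqref{horiz} gives
\begin{equation}\label{deriv}
\partial\big(a(\bar g)\big)=(\nabla a)(\bar g)\qquad\text{for }a\in E_\lambda\otimes K.
\end{equation}
The same identity holds in each frame $\mathbf e_z$.

\begin{lem}\label{norel}
Fix $\lambda$ and $D$. For almost all $\pp$:
\begin{itemize}
\item[(i)] no non-zero $a\in E_\lambda\otimes K$ of height at most $D$ satisfies $a(\bar g)=0$;
\item[(ii)] the function $1$ and the coordinates of $\tau_1$ satisfy no non-trivial $K$-linear relation with coefficients of height at most $D$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose $a(\bar g)=0$. The span of the $\nabla^ja$ is already spanned by those with $j<\dim E_\lambda$, so it has bounded height. It is $G$-stable by Lemma \ref{transfer}, and its elements vanish at $\bar g$ by \eqref{deriv}. Thus all translates of $a$ vanish at $\bar g$, and $a=0$.

For (ii), the coordinates of $\tau_1$ are the values at $\bar g$ of fixed regular functions on $\Omega/P^-$, which together with $1$ are linearly independent. For a fixed large $n$ these have the form $a/h^n$ with $a\in E_{n\lambda_0}$. Now apply (i).
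\end{proof}

\subsection{Zeros and Poles}

For each fixed $\lambda$, the vectors $\nabla^jh_\lambda$ with $0\leq j<\dim E_\lambda$ form a basis of $E_\lambda\otimes\C(S)$, by irreducibility. Their determinant is a fixed non-zero function. Hence, for almost all $\pp$,
\begin{equation}\label{cyclic}
\text{the vectors }\nabla^jh_\lambda\text{ span }E_\lambda\otimes K.
\end{equation}
This bounds multiplicities, as in Ogus's study of the Hasse locus \cite{Ogu01}.

\begin{lem}\label{poles}
For almost all $\pp$ the following hold.
\begin{itemize}
\item[(i)] Each $h_\alpha(\bar g)$ is non-zero, and vanishes to order $O(1)$ at each point of $S(k)$.
\item[(ii)] The number of zeros of $h_\alpha(\bar g)$ on $S_k$, counted with multiplicity, is $p\,d_{\alpha'}+O(1)$. Here $d_\beta$ is the degree of the line bundle on $\overline S$ obtained from $\cP^+$ and $\lambda_\beta$, and $d_{\alpha'}\geq1$.
\item[(iii)] On $S_k$, the elements $\tau$, $m^{\pm1}$ and $b$ have poles only at the non-ordinary points, and these poles have order $O(1)$. At a boundary point, $\tau$ has a pole of order $O(1)$ and $m^{\pm1}$ has one of order $O(p)$. In particular, $\tau$ and $m^{\pm1}$ have height $O(p)$.
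\end{itemize}
\end{lem}

\begin{proof}
Each member $a$ of a basis of $E_{\lambda_\alpha}$ is a combination of the $\nabla^jh_\alpha$, with $j$ bounded and with fixed rational functions as coefficients. By \eqref{deriv}, $a(\bar g)$ is the same combination of the $\partial^j(h_\alpha(\bar g))$. At any $z\in S(k)$ one of the $a(\bar g)$ is a unit. This proves (i).

For a boundary point $z$, let $\bar g_z$ be the matrix attached to the frame $\mathbf e_z$ and a logarithmic Frobenius lift. It is regular at $z$, and the same argument gives $\ord_zh_\alpha(\bar g_z)=O(1)$. Write $\mathbf e=\mathbf e_zq$, so that $q^{\pm1}$ has a pole of order $O(1)$. By Lemma \ref{rules},
\begin{equation}\label{bdry}
\bar g\in q^{-1}\,\bar g_z\,F(q_M)\,U^-(K).
\end{equation}
Hence $\ord_zh_\alpha(\bar g)=-p\ord_z\lambda_{\alpha'}(q_M)+O(1)$. Summing over the boundary gives the count in (ii).

Suppose that $d_{\alpha'}\leq0$, so that $h_\alpha(\bar g)$ has $O(1)$ zeros on $S_k$. Take $a\in E_{\lambda_\alpha}$ not proportional to $h_\alpha$. By \eqref{bdry}, the function $r=a(\bar g)/h_\alpha(\bar g)$ has poles of order $O(1)$ at the boundary, so its height is bounded. Then $a-rh_\alpha$ contradicts Lemma \ref{norel}(i).

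Finally, the coordinates of the three components of a point of $\Omega$ are fixed regular functions on $G$ divided by a power of $h$. With (i) and Lemma \ref{slope}, this gives (iii) on $S_k$. At the boundary, \eqref{bdry} gives $\tau=q^{-1}\tau_zq_M$ and $m=q_M^{-1}m_zF(q_M)$, where the components $\tau_z$, $m_z^{\pm1}$ of $\bar g_z$ have poles of order $O(1)$. There are $O(p)$ non-ordinary points by (ii).
\end{proof}

\subsection{Generation by the Kodaira--Spencer Class}

Let $\g_c$ be the sum of the simple factors of $\g$ on which $\nu$ is trivial. Let $\m_\nc$ be the degree zero part of the sum of the other factors, so that $\m=\m_\nc\oplus\g_c$. The generation argument for the second claim below is a familiar one in Hodge theory; compare \cite{BKU24,Urb22}.

\begin{lem}\label{generate}
For almost all $\pp$, the elements $\nabla'^j\theta$ span $\g_{-1}\otimes K$, and $[\g_{-1},\g_1]=\m_\nc$.
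\end{lem}

\begin{proof}
Let $\mathfrak a$ be the span of the $\nabla'^j\theta$. In the frame $\mathbf e\tau$ the connection is $\nabla'+\theta$, and $h$ has the same coordinates as before, since it is fixed by $U^+$. The span of all vectors $\eta_1\cdots\eta_rh$, with $r\geq0$ and $\eta_i\in\mathfrak a$, is stable under $\nabla'$ and $\theta$. By \eqref{cyclic} it is all of $E_{\lambda_0}\otimes K$. Comparing the parts of degree one less than that of $h$ gives $\mathfrak ah=(\g_{-1}\otimes K)h$. The map $\eta\mapsto\eta h$ is injective on $\g_{<0}$, so $\mathfrak a=\g_{-1}\otimes K$.

For $\alpha\in\Delta$ the weight $\lambda_0-\alpha$ occurs in $E_{\lambda_0}$. By what we have just shown, $\alpha$ is a sum of roots of degree one, and being simple it has degree one. So $\g$ is generated by $\g_{-1}$, $\g_0$ and $\g_1$. It follows that $\g_{<0}\oplus[\g_{-1},\g_1]\oplus\g_{>0}$ is an ideal, necessarily the sum of the factors on which $\nu$ is non-trivial.
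\end{proof}

\section{Transversality to the Schubert Divisors}\label{transsec}

In Igusa's theorem it is essential that the Hasse invariant has simple zeros. This can fail in a general family, but we will show that most of the zeros are simple. The tool is Stepanov's method of auxiliary functions, applied to solutions of differential equations as in \cite{HB96} and to common zeros as in \cite{CZ13}.

\begin{prop}\label{stepanov}
Let $Z\subset Y\times_RS$ be a closed subset whose fibre over the generic point of $S$ has codimension at least two. For every $\varepsilon>0$ and almost all $\pp$, at most $\varepsilon p$ points $z\in S(k)$ satisfy $(\bar g(z),z)\in Z$.
\end{prop}

\begin{proof}
Components of $Z$ which do not dominate $S$ account for $O(1)$ points, so we discard them. Let $\mathcal K$ be the function field of the scheme $S$, and let $d=\dim Y$. There are constants $C_1,C_2>0$ with the following properties for large $n$. The space $E_{n\lambda_0}\otimes\mathcal K$ has dimension at least $C_1n^d$. Its subspace of sections vanishing on $Z_{\mathcal K}$ is cut out by at most $C_2n^{d-2}$ linear forms $l$.

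Put $r=\lfloor C_1n^2/2C_2\rfloor$. Counting dimensions, we find $a\neq0$ annihilated by all the forms $\nabla^jl$ with $j<r$. We scale $a$ to have coordinates in $\cO(S)$. By the Leibniz rule, $\nabla^ja$ vanishes on $Z$ for all $j<r$.

With $n$ and $a$ fixed, Lemma \ref{norel}(i) shows that $a(\bar g)\neq0$ for almost all $\pp$. This function is regular on $S_k$. By \eqref{bdry} it has at most $C_3np+O_n(1)$ poles, with $C_3$ independent of $n$. At each point $z$ that we are counting, its derivatives of order less than $r$ vanish by \eqref{deriv}. For $p>r$ it therefore vanishes there to order at least $r$. So there are at most $(C_3np+O_n(1))/r$ such points. It remains to choose $n$ with $C_3n/r<\varepsilon/2$.
\end{proof}

\begin{prop}\label{simple}
For every $\varepsilon>0$ and almost all $\pp$, the map $\bar g:S_k\to Y_k$ meets $D_\alpha$ in $p\,d_{\alpha'}/e$ points, up to an error of at most $\varepsilon p$. At all but $\varepsilon p$ of these points it is transverse to $D_\alpha$ and lies on no other $D_\beta$. In particular, for almost all $\pp$ and every $\alpha\in\Delta$, such a point exists.
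\end{prop}

\begin{proof}
The connection defines a vector field $\delta$ on $Y\times S$ lifting $\partial$, and by \eqref{horiz} the graph of $\bar g$ is tangent to $\delta$. Let $x$ be a local equation of $D_\alpha$. The non-transverse intersections then lie in the closed set $Z_\alpha=\{x=\delta x=0\}$.

Suppose that the generic fibre of $Z_\alpha$ had codimension one. As $D_\alpha$ is geometrically integral, $\delta x$ would be divisible by $x$. Then $\nabla h_\alpha$ would vanish along $eD_\alpha$, and so be proportional to $h_\alpha$. This contradicts the irreducibility of $E_{\lambda_\alpha}$. Thus Proposition \ref{stepanov} applies to $Z_\alpha$, and also to $(D_\alpha\cap D_\beta)\times S$ for $\beta\neq\alpha$. We conclude by Lemma \ref{poles}(i) and (ii).
\end{proof}

\section{The Monodromy Group of a Curve}\label{monosec}

In this section $\Gamma\subset\cM(\Z_p)$ is the monodromy group of the curve $S$, and $\overline\Gamma$ is its image in $\cM(\F_p)$. All statements are made for almost all ordinary $\pp$.

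\subsection{Invariant Subspaces}

\begin{lem}\label{invariant}
Fix $n$. Every $\overline\Gamma$-stable subspace $\Sigma\subset\g^{\otimes n}\otimes k$ is stable under $\m_\nc$. If $\Sigma\subset\g_c^{\otimes n}\otimes k$, it is also stable under $\g_c$.
\end{lem}

\begin{proof}
Let $\bar y\in M(K^s)$ be the reduction of the element $y$ of Lemma \ref{slope}. Each subspace $F^i\Sigma$ is $\overline\Gamma$-stable, so $\bar y(F^i\Sigma\otimes K^s)$ descends to a subspace $N_i\subset\g^{\otimes n}\otimes K$. From $\bar y=mF(\bar y)$ we get $N_{i+1}=mF(N_i)$. Lemma \ref{poles}(iii) then gives
\[ p\hgt(N_i)\leq\hgt(N_{i+1})+O(p). \]
The sequence $N_i$ is periodic, because $\Sigma$ is defined over a finite field. Taking a term of largest height, we find that $N=N_0$ has bounded height.

By \eqref{Beq} we have $\partial\bar y=-B\bar y$, so $N$ is stable under $\nabla'=\partial+A_0+[\theta,\tau_1]$. Choose a basis of $N$ and a basis of its annihilator, both of bounded height. For $v$ and $l$ in these bases,
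\[ l(\partial v+A_0v)+l([\theta,\tau_1]v)=0. \]
This is a linear relation of bounded height between $1$ and the coordinates of $\tau_1$. By Lemma \ref{norel}(ii) it is trivial. Hence the stabilizer of $N$ in $\m\otimes K$ contains $[\theta,\g_1\otimes K]$.

This stabilizer is preserved by $\nabla'$, and so is $\g_1\otimes K$. By induction the stabilizer contains $[\nabla'^j\theta,\g_1\otimes K]$ for all $j$. So it contains $\m_\nc$, by Lemma \ref{generate}. As $\m_\nc$ is normalized by $\bar y$, the first claim follows.

On $\g_c^{\otimes n}\otimes K$ the connections $\nabla'$ and $\nabla$ agree. The second claim therefore follows from Lemma \ref{transfer}.
\end{proof}

\subsection{The Image Modulo \texorpdfstring{$p$}{p}}

For a subgroup $\Pi\subset\GL_n(\F_p)$, let $\Pi^+$ be the subgroup generated by its elements of order $p$. Let $\mathbf N$ be the algebraic group generated by the one-parameter groups $s\mapsto\exp(s\log\gamma)$, for $\gamma\in\Pi$ of order $p$. Nori's theorem \cite[Theorem B]{Nor87} says that $\Pi^+=\mathbf N(\F_p)^+$ when $p$ is large in terms of $n$.

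\begin{prop}\label{modp}
The logarithms of the elements of order $p$ in $\overline\Gamma$ span $\m^\der(\F_p)$, and $\overline\Gamma$ contains the image of $\widetilde\cM(\F_p)$.
\end{prop}

\begin{proof}
\step{The derived group} An element $\gamma\in\overline\Gamma$ of order $p$ is unipotent, so its powers lie in $M^\der$. This group is defined by equations of bounded degree, so it contains $\exp(s\log\gamma)$ for all $s$. Thus the group $\mathbf N$ attached to $\overline\Gamma$ lies in $M^\der$.

Let $\mathfrak l$ be the $k$-span of the logarithms. It is a $\overline\Gamma$-stable subspace of $\m^\der=\m_\nc^\der\oplus\g_c$, so it is stable under $\m_\nc$ by Lemma \ref{invariant}. It is therefore the sum of an ideal of $\m_\nc^\der$ and of $\mathfrak l\cap\g_c$. The latter is an ideal by the same lemma. So $\mathfrak l$ is a sum of simple factors of $\m^\der\otimes k$.

Suppose that $\mathfrak l$ omits a simple factor $\mathfrak s$. Then the elements of order $p$ act trivially on $\mathfrak s$, so the image of $\overline\Gamma$ in $\GL(\mathfrak s)$ has order prime to $p$. By Jordan's theorem this image has an abelian subgroup of index at most $J$, where $J$ depends only on $\dim G$. Its irreducible representations then have dimension at most $J$. Hence $\mathfrak s^{\otimes J}$ has a $\overline\Gamma$-stable flag with steps of dimension at most $J$, and this flag is $\mathfrak s$-stable by Lemma \ref{invariant}. But let $v\in\mathfrak s$ be a root vector. Then $v^{\otimes J}$ is a highest weight vector of weight $2J<p$ for the corresponding $\mathfrak{sl}_2$, so some step has dimension at least $2J+1$. This is a contradiction.

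We conclude that $\mathfrak l=\m^\der\otimes k$, and so $\mathbf N=M^\der$. By Nori's theorem $\overline\Gamma$ contains $\cM^\der(\F_p)^+$. This is the image of $\widetilde\cM^\der(\F_p)$, since $\widetilde\cM^\der$ is simply connected.

\step{The torus quotient} It remains to show that the preimage of $\overline\Gamma$ in $\widetilde\cM(\F_p)$ surjects onto $\widetilde T(\F_p)$, where $\widetilde T=\widetilde\cM/\widetilde\cM^\der$. The $\varpi_\alpha$ with $\alpha\in\Delta$ form a basis of the characters of $\widetilde T$. So $\widetilde T(\F_p)$ is a product of groups $\F_{p^r}^\times$, one for each orbit of $\alpha\mapsto\alpha'$, where $r$ is the length of the orbit.

Fix $\alpha$. By Proposition \ref{simple}, there is a point $z$ at which $\bar g$ is transverse to $D_\alpha$ and lies on no other $D_\beta$. Since $\widetilde G\to G$ is \'etale, $\bar g$ lifts to $\widetilde G$ over the completed local ring at $z$. The Levi component $\widetilde m$ of the lift is defined over the local field $K_z$ and lifts $m$. Moreover $\ord_z\varpi_\beta(\widetilde m)$ is $-1$ for $\beta=\alpha$, and $0$ otherwise.

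A solution of $\widetilde y=\widetilde mF(\widetilde y)$ defines a homomorphism $\mathrm{Gal}(K_z^s/K_z)\to\widetilde\cM(\F_p)$. It lifts the local monodromy modulo $p$ up to conjugation by $\cM(\F_p)$, and this conjugation is trivial on $\widetilde T$. If the orbit of $\beta$ has length $r$, then
\[ \varpi_\beta(\widetilde y)^{1-p^r}=\varpi_\beta(\widetilde m)\,\varpi_{\beta'}(\widetilde m)^p\,\varpi_{\beta''}(\widetilde m)^{p^2}\cdots\qquad(r\text{ factors}). \]
The right side has valuation $-1$ when $\beta=\alpha$, and is a unit when $\beta$ is not in the orbit of $\alpha$. By Kummer theory, the image of $\mathrm{Gal}(K_z^s/K_z)$ in $\widetilde T(\F_p)$ is exactly the factor belonging to the orbit of $\alpha$. Letting $\alpha$ vary completes the proof.
\end{proof}

\subsection{The Image Modulo \texorpdfstring{$p^2$}{p2}}

The wild part of the torus quotient need not be visible at a single simple zero, and we detect it by a global argument. We use Buium's arithmetic logarithmic derivative \cite{Bui95}, reduced modulo $p$:
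\[ \psi_0:(\Lambda^{\mathrm{ur}})^\times\to K^s,\qquad\psi_0(x)=\frac{F(x)-x^p}{p\,x^p}\bmod p. \]
This is a Galois-equivariant homomorphism which depends only on $x$ modulo $p^2$. Writing $\bar x$ for the reduction of $x$, it satisfies
\[ \psi_0(Fx)=\psi_0(x)^p,\qquad\psi_0(1+px)=\bar x^p,\qquad\partial\psi_0(x)=t^{p-1}\Big(\frac{\partial\bar x}{\bar x}\Big)^p-\frac{\partial\bar x}{\bar x}. \]

Let $T=\cM/\cM^\der$, with Lie algebra $\ft$ and cocharacter lattice $X_*$. On $T(\Lambda^{\mathrm{ur}})=X_*\otimes(\Lambda^{\mathrm{ur}})^\times$ and on $\ft\otimes K^s=X_*\otimes K^s$, the Frobenius has the form $\sigma\otimes F$ for an automorphism $\sigma$ of $X_*$. Composing the projection to $T$ with $\sigma\otimes\psi_0$, we get a homomorphism
\[ \psi:\cM(\Lambda^{\mathrm{ur}})\to\ft\otimes K^s. \]
It commutes with $F$, and it sends $1+p\xi$ to the image of $F(\xi)$ in $\ft\otimes K^s$. In particular it maps $\cM(\Z_p)$ to $\ft(\F_p)$.

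\begin{prop}\label{wild}
We have $\psi(\Gamma)=\ft(\F_p)$.
\end{prop}

\begin{proof}
Suppose that a non-zero linear form $l$ on $\ft(\F_p)$ kills $\psi(\Gamma)$. Extend $l$ linearly to $\ft\otimes K^s$, and pull it back to $\m\otimes K^s$. Then $l(F\xi)=l(\xi)^p$.

\step{An Artin--Schreier equation} By our assumption, $l\psi(y)$ is Galois-invariant and so lies in $K$. Put $\kappa=l[b,F\tau_1]$. Applying $l\psi$ to $y=m'F(y)$ and using Lemma \ref{slope}, we get
\[ l\psi(y)-(l\psi(y))^p=l\psi(\hat m)+\kappa^p. \]
So the function $v=l\psi(y)+\kappa\in K$ satisfies
\begin{equation}\label{AS}
v-v^p=l\psi(\hat m)+\kappa.
\end{equation}
The $\lambda_\alpha$ form a basis of $\ft^\vee\otimes k$, and $\lambda_\alpha(\hat m)=h_\alpha(g)^{-1}$. Thus $l\psi(\hat m)$ is a $k$-linear combination of the $\psi_0(h_\alpha(g))$, where $h_\alpha(g)\in\widehat\cO_S$. By Lemma \ref{poles}, the right side of \eqref{AS} has poles on $S_k$ only at the non-ordinary points, and these have order $O(p)$. Hence the poles of $v$ on $S_k$ lie at these points and have order $O(1)$.

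\step{Differentiating} Let $\bar B$ be the image of $B$ in $\ft\otimes K$. By \eqref{Beq} and the formula for $\partial\psi_0$,
\begin{align*}
\partial\,l\psi(\hat m)&=-t^{p-1}\big(l(A_0)+l[\theta,\tau_1]\big)^p+l(\sigma\bar B),\\
\partial\kappa&=t^{p-1}\big(l[\theta,\tau_1]\big)^p-\chi,\qquad\text{where }\chi=l[\Ad(m^{-1})\theta,F\tau_1].
\end{align*}
Adding these equations and using \eqref{AS} gives
\[ \chi=-\partial v-t^{p-1}l(A_0)^p+l(\sigma\bar B). \]
So on $S_k$ the function $\chi$ has poles only at the $O(p)$ non-ordinary points, each of order $O(1)$. At the boundary points, its definition and Lemma \ref{poles}(iii) show that its poles have order $O(p)$. Therefore $\hgt(\chi)=O(p)$.

\step{Extracting a $p$-th root} We have $\partial F(\tau_1)=0$ and $\partial\circ\Ad(m^{-1})=\Ad(m^{-1})\circ\nabla'$. Hence
\[ \partial^j\chi=l\big[\Ad(m^{-1})\nabla'^j\theta,\ F\tau_1\big]. \]
By Lemma \ref{generate}, the vectors $\Ad(m^{-1})\nabla'^j\theta$ with $j<\dim\g_{-1}$ form a basis of $\g_{-1}\otimes K$. These vectors and the functions $\partial^j\chi$ have height $O(p)$. Solving the linear system, we find that for every $\eta\in\g_{-1}(\F_p)$ the function
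\[ l[\eta,F\tau_1]=\big(l[\eta,\tau_1]\big)^p \]
has height $O(p)$. So $l[\eta,\tau_1]$ has bounded height. Since $[\g_{-1},\g_1]=\m_\nc$ surjects onto $\ft$, we can choose $\eta$ so that $l[\eta,\cdot\,]$ is non-zero on $\g_1$. Then a non-trivial constant linear combination of the coordinates of $\tau_1$ equals a function of bounded height. This contradicts Lemma \ref{norel}(ii).
\end{proof}

\begin{prop}\label{curveprop}
The group $\Gamma$ contains the kernel of $\cM(\Z_p)\to\cM(\F_p)$ and the image of $\widetilde\cM(\Z_p)$.
\end{prop}

\begin{proof}
Let $\mathfrak k\subset\m(\F_p)$ be the subspace of those $\xi$ for which $1+p\xi$ lies in $\Gamma$ modulo $p^2$. Suppose $\gamma\in\Gamma$ has reduction $\bar\gamma$ of order $p$. For $p\geq2\,\mathrm{rank}\,L$ we have $(\gamma-1)^p\equiv0\pmod{p^2}$, and the binomial theorem gives $\gamma^p\equiv1+p\log\bar\gamma\pmod{p^2}$. By Proposition \ref{modp}, $\mathfrak k$ therefore contains $\m^\der(\F_p)$.

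By Proposition \ref{wild}, the cokernel of $\mathfrak k\to\ft(\F_p)$ is a quotient of $\overline\Gamma$. But $\overline\Gamma$ has no non-trivial quotient which is a $p$-group, because it contains the perfect group $\cM^\der(\F_p)^+$ with index prime to $p$. So $\mathfrak k=\m(\F_p)$. Taking $p$-th powers, we see that $\Gamma$ fills out every graded piece of the congruence filtration. Being closed, it contains the kernel of reduction. The second claim now follows from Proposition \ref{modp}.
\end{proof}

\section{Applications}\label{appsec}

\subsection{The General Case}

\begin{proof}[Proof of Theorem \ref{mainthm}]
\step{Curves} Let the base be a curve $S_0$, and let $S$ be the cover used in \S\ref{framesec}. The monodromy group of $S$ is contained in that of $S_0$, so Proposition \ref{curveprop} gives the lower bound.

For the upper bound, recall that the tensors $s$ of Proposition \ref{normalform}(ii) come from $S_0$. They satisfy $\varphi(s)=p^{\deg s}s$ there, since they do so on $S$. Each of them therefore defines a monodromy-invariant tensor on the graded pieces of the slope filtration over $S_0$. Under the trivialization $y$ of Lemma \ref{slope}, this tensor is $y^{-1}s=s$. So the monodromy of $S_0$ fixes $I$ and commutes with $\mu$, which means that it lies in $\cM(\Z_p)$.

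\step{Higher dimension} Replacing $S$ by a dense open subscheme changes neither $G$ nor $\Gamma_\pp$, so we may embed $S$ in an affine space. Cut it down to a curve by generic affine hyperplanes. This gives a family over a curve defined over a finitely generated ring $R'\subset\C$, a localization of the polynomial ring over $R$ in the coefficients of the hyperplanes. By the Lefschetz theorem for fundamental groups, its complex monodromy group is again $G$.

The theorem for curves holds over a non-empty open subset of $\Spec R'$. For almost all $\pp$, this subset contains a general linear section of $S_k$. Suppose that $\pp$ is ordinary. The Frattini subgroup of the compact $p$-adic Lie group $\Gamma_\pp$ is open, and so defines a connected finite \'etale cover of $S_k^{\mathrm{ord}}$. By Bertini's theorem \cite[6.3]{Jou83}, a general linear section meets $S_k^{\mathrm{ord}}$ and has irreducible preimage in this cover. Its $p$-adic monodromy group is then all of $\Gamma_\pp$, and the two inclusions follow.

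Finally, $\widetilde\cM\to\cM$ is an \'etale isogeny whose kernel has order $|\pi_1(G)|$. It induces an isomorphism on the kernels of reduction, and by Lang's theorem its cokernel on $\Z_p$-points has order at most $|\pi_1(G)|$.
\end{proof}

\subsection{The Symplectic Case}

\begin{proof}[Proof of Theorem \ref{spthm}]
To show that almost all $\pp$ are ordinary, we may pass to a linear section as above and assume that $S$ is a curve. Poincar\'e duality and the hard Lefschetz theorem give a horizontal alternating form $Q$ on $H$. It is perfect after localizing $R$, the Hodge filtration is self-dual for it, and $Q(\varphi a,\varphi a')=p^wF(Q(a,a'))$. Frames are then symplectic bases adapted to the Hodge filtration.

Give $V_W$ the $\Z_p$-structure and grading defined by such a basis. By Mazur's theorem, applied over $W(k')$ as before, $\varphi=g\,\mu(p)\circ F$ with $g$ integral, and $g$ is symplectic. This is the normal form of Proposition \ref{normalform}(iii), now obtained without an ordinary point. Lemma \ref{rules} and the proof of Lemma \ref{poles}(i) use nothing else, so $\bar g\in\Omega(K)$ for almost all $\pp$. The first part of the proof of Lemma \ref{slope} then shows that $\pp$ is ordinary.

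Since $\Sp(V)$ is simply connected, Theorem \ref{mainthm} gives $\Gamma_\pp=\cM(\Z_p)$. The form $Q$ pairs $L_i$ with $L_{w-i}$, so $\cM=\prod_{i<w/2}\GL(L_i)$. For an abelian scheme and $w=1$, the module $L_0$ is dual to the Tate module of the $p$-power torsion points.
\end{proof}

\subsection{Counting Non-Ordinary Fibres}

\begin{proof}[Proof of Theorem \ref{countthm}]
Let $n$ be the degree of the cover $S\to S_0$ of \S\ref{framesec}. It is finite \'etale away from $O(1)$ points of $S_{0,k}$. By Lemma \ref{slope}, the non-ordinary points of $S_k$ are those at which $\bar g$ meets $\bigcup D_\alpha$. Proposition \ref{simple} therefore gives the first claim, with
\[ c=\frac1{ne}\sum_{\alpha\in\Delta}d_\alpha. \]
This number is independent of $\pp$, because $\alpha\mapsto\alpha'$ is a permutation.

For an abelian scheme with $G=\Sp_{2g}$, the set $\Delta$ has a single element $\alpha$. The line bundle attached to $\varpi_\alpha$ is the determinant of the Hodge bundle on $\overline S$, so $c$ is its degree divided by $n$. The Hasse--Witt matrix is the block of $\bar g$ on $L_0$, and its determinant is an equation for $D_\alpha$. The last claim is thus the transversality in Proposition \ref{simple}.
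\end{proof}

\begin{thebibliography}{KKMS73}
\small
\bibitem[AP08]{AP08} J. Achter and R. Pries. Monodromy of the $p$-rank strata of the moduli space of curves. \emph{Int. Math. Res. Not.}, 2008.
\bibitem[Bha26]{Bha26} T. Bhatnagar. Local monodromy of unit root $F$-isocrystals from Shimura varieties. arXiv:2607.10054.
\bibitem[BKU24]{BKU24} G. Baldi, B. Klingler, and E. Ullmo. On the distribution of the Hodge locus. \emph{Invent. Math.}, 235, 2024.
\bibitem[BO78]{BO78} P. Berthelot and A. Ogus. \emph{Notes on Crystalline Cohomology}. Princeton, 1978.
\bibitem[Bui95]{Bui95} A. Buium. Differential characters of abelian varieties over $p$-adic fields. \emph{Invent. Math.}, 122, 1995.
\bibitem[CFV25]{CFV25} X. Caruso, F. F\"urnsinn, and D. Vargas-Montoya. Galois groups of reductions modulo $p$ of $D$-finite series. arXiv:2504.09429.
\bibitem[CGP15]{CGP15} B. Conrad, O. Gabber, and G. Prasad. \emph{Pseudo-reductive Groups}. Cambridge, second edition, 2015.
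\bibitem[Cha08]{Cha08} C.-L. Chai. Methods for $p$-adic monodromy. \emph{J. Inst. Math. Jussieu}, 7, 2008.
\bibitem[CHT17]{CHT17} A. Cadoret, C.-Y. Hui, and A. Tamagawa. Geometric monodromy---semisimplicity and maximality. \emph{Ann. of Math.}, 186, 2017.
\bibitem[CP23]{CP23} R. Cavalieri and R. Pries. Mass formula for non-ordinary curves in one dimensional families. arXiv:2308.14891.
\bibitem[CZ13]{CZ13} P. Corvaja and U. Zannier. Greatest common divisors of $u-1$, $v-1$ in positive characteristic and rational points on curves over finite fields. \emph{J. Eur. Math. Soc.}, 15, 2013.
\bibitem[DAd23]{DAd23} M. D'Addezio. Parabolicity conjecture of $F$-isocrystals. \emph{Ann. of Math.}, 198, 2023.
\bibitem[Del71]{Del71} P. Deligne. Th\'eorie de Hodge II. \emph{Publ. Math. IH\'ES}, 40, 1971.
\bibitem[Eke91]{Eke91} T. Ekedahl. The action of monodromy on torsion points of Jacobians. In \emph{Arithmetic Algebraic Geometry (Texel, 1989)}. Birkh\"auser, 1991.
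\bibitem[FC90]{FC90} G. Faltings and C.-L. Chai. \emph{Degeneration of Abelian Varieties}. Springer, 1990.
\bibitem[HB96]{HB96} D. R. Heath-Brown. An estimate for Heilbronn's exponential sum. In \emph{Analytic Number Theory}, vol. 2. Birkh\"auser, 1996.
\bibitem[Hid09]{Hid09} H. Hida. Irreducibility of the Igusa tower. \emph{Acta Math. Sin.}, 25, 2009.
\bibitem[HK94]{HK94} O. Hyodo and K. Kato. Semi-stable reduction and crystalline cohomology with logarithmic poles. \emph{Ast\'erisque}, 223, 1994.
\bibitem[Igu68]{Igu68} J. Igusa. On the algebraic theory of elliptic modular functions. \emph{J. Math. Soc. Japan}, 20, 1968.
\bibitem[Jou83]{Jou83} J.-P. Jouanolou. \emph{Th\'eor\`emes de Bertini et applications}. Birkh\"auser, 1983.
\bibitem[Kat73]{Kat73} N. Katz. $p$-adic properties of modular schemes and modular forms. In Lecture Notes in Math. 350. Springer, 1973.
\bibitem[Kat79]{Kat79} N. Katz. Slope filtration of $F$-crystals. \emph{Ast\'erisque}, 63, 1979.
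\bibitem[KKMS73]{KKMS73} G. Kempf, F. Knudsen, D. Mumford, and B. Saint-Donat. \emph{Toroidal Embeddings I}. Springer, 1973.
\bibitem[KS99]{KS99} N. Katz and P. Sarnak. \emph{Random Matrices, Frobenius Eigenvalues, and Monodromy}. AMS, 1999.
\bibitem[KS21]{KS21} A. Kret and S. W. Shin. $H^0$ of Igusa varieties via automorphic forms. arXiv:2102.10690.
\bibitem[LSZ08]{LSZ08} J. Lu, M. Sheng, and K. Zuo. An Arakelov inequality in characteristic $p$ and upper bound of $p$-rank zero locus. arXiv:0811.1529.
\bibitem[Maz73]{Maz73} B. Mazur. Frobenius and the Hodge filtration (estimates). \emph{Ann. of Math.}, 98, 1973.
\bibitem[MVW84]{MVW84} C. Matthews, L. Vaserstein, and B. Weisfeiler. Congruence properties of Zariski-dense subgroups I. \emph{Proc. London Math. Soc.}, 48, 1984.
\bibitem[Nor87]{Nor87} M. Nori. On subgroups of $\GL_n(\F_p)$. \emph{Invent. Math.}, 88, 1987.
\bibitem[Ogu01]{Ogu01} A. Ogus. On the Hasse locus of a Calabi--Yau family. \emph{Math. Res. Lett.}, 8, 2001.
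\bibitem[Rib75]{Rib75} K. Ribet. $p$-adic interpolation via Hilbert modular forms. In Proc. Sympos. Pure Math. 29. AMS, 1975.
\bibitem[Ste76]{Ste76} J. Steenbrink. Limits of Hodge structures. \emph{Invent. Math.}, 31, 1976.
\bibitem[Urb22]{Urb22} D. Urbanik. Algebraic cycle loci at the integral level. arXiv preprint, 2022.
\bibitem[vHX21]{vHX21} P. van Hoften and L. X. Xiao. Monodromy and irreducibility of Igusa varieties. arXiv:2102.09870.
\bibitem[Zhu26]{Zhu26} H. J. Zhu. Construction of generically ordinary families of hyperelliptic curves. arXiv:2606.31783.
\end{thebibliography}

\end{document}
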